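# Convergence of the Multi-Component Cahn–Hilliard System to the Mullins–Sekerka Flow with Triple Junctions and Arbitrary Contact Angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sharp interface limit of the Cahn–Hilliard system with a multi-well potential and a nonlinear Robin boundary condition in a bounded smooth domain of any dimension. We prove convergence to the multi-phase Mullins–Sekerka flow for as long as this flow has a strong solution. The interfaces may form triple junctions and may meet the boundary, at the angles given by Young's law. The potential needs no symmetry or nondegeneracy, and convergence of the energy is assumed only at the initial time. The proof rests on a weak–strong uniqueness theorem, obtained by adding a cubic multiscale correction to the relative energy. In the plane we also construct strong solutions for arbitrary angles.

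## 1 Introduction

Fix a bounded, connected, smooth open set $\Omega\subset\mathbb R^N$, $N\ge2$, and write $\nu$ for its exterior normal. For $\varepsilon>0$ the Cahn–Hilliard system (CH) for $u_\varepsilon,w_\varepsilon:\Omega\times[0,T]\to\mathbb R^m$ reads
$$\partial_tu_\varepsilon=\Delta w_\varepsilon,\qquad w_\varepsilon=-\varepsilon\Delta u_\varepsilon+\tfrac1\varepsilon Df(u_\varepsilon)\quad\text{in }\Omega\times(0,T),\tag{CH1}$$
$$\partial_\nu w_\varepsilon=0,\qquad\varepsilon\partial_\nu u_\varepsilon+D\sigma(u_\varepsilon)=0\quad\text{on }\partial\Omega\times(0,T),\tag{CH2}$$
$$u_\varepsilon|_{t=0}=u_{0,\varepsilon}\quad\text{in }\Omega.\tag{CH3}$$
The potential $f\in C^1(\mathbb R^m)$ and the wall energy density $\sigma\in C^1(\mathbb R^m)$ satisfy
$$f\ge0,\quad\{f=0\}=\{a_1,\dots,a_P\},\quad\liminf_{|u|\to\infty}|u|^{-2}f(u)>0,\quad\sigma,D\sigma\text{ bounded}.\tag{1.1}$$

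*Motivation of (CH).* The system models phase separation in a mixture, the wells $a_i$ being the pure phases. It is the $H^{-1}$-gradient flow of
$$E_\varepsilon(u)=\int_\Omega\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon f(u)\,dx+\int_{\partial\Omega}\sigma(u)\,d\mathcal H^{N-1}.$$
For $m=1$ the $L^2$-gradient flow of this energy is the Allen–Cahn problem of Abels and Moser [1].

By a *solution* of (CH) we mean $u_\varepsilon\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$ and $w_\varepsilon\in L^2(0,T;H^1)$, with $Df(u_\varepsilon)\in L^2$, such that the Neumann problem for $w_\varepsilon$ holds weakly, the other equations hold a.e., and
$$E_\varepsilon(u_\varepsilon(t))+\int_0^t\|\nabla w_\varepsilon\|_{L^2}^2\le E_\varepsilon(u_{0,\varepsilon})\quad\text{for all }t.\tag{1.2}$$

*Formal Sharp Interface Limit for (CH).* Let $\operatorname{dist}_f$ be the geodesic distance of the metric $\sqrt{2f(u)}\,|du|$. Following Baldo [6] and Modica [22], define the surface and wall tensions
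$$c_{ij}=\operatorname{dist}_f(a_i,a_j),\qquad\gamma_i=\gamma(a_i),\qquad\gamma(z)=\inf_{z'}\{\sigma(z')+\operatorname{dist}_f(z',z)\}.$$
In the limit $\Omega$ splits into phases $A_i(t)$ on which $u=a_i$. On the interface $\Gamma_{ij}$ let $n_{ij}$ be the normal pointing into $A_j$, let $H_{ij}=\operatorname{div}_{\Gamma_{ij}}n_{ij}$, and let $V_{ij}$ be the normal velocity. The expected limit is the multi-phase Mullins–Sekerka flow (MS):
$$\Delta w=0\text{ in }A_i,\qquad\partial_\nu w=0\text{ on }\partial\Omega,\qquad(a_i-a_j)V_{ij}=[\![\partial_{n_{ij}}w]\!]\text{ on }\Gamma_{ij},\tag{MS1}$$
$$c_{ij}H_{ij}=(a_i-a_j)\cdot w\quad\text{on }\Gamma_{ij},\tag{MS2}$$
$$c_{ij}n_{ij}+c_{jk}n_{jk}+c_{ki}n_{ki}=0\text{ at triple junctions},\qquad c_{ij}\,n_{ij}\cdot\nu=\gamma_i-\gamma_j\text{ on }\Gamma_{ij}\cap\partial\Omega.\tag{MS3}$$
The jump is taken in the direction $n_{ij}$. Formal derivations are due to Pego [23] for two phases and to Bronsard, Garcke and Stoth [8] for several. See also [13] for contact lines.

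To prevent a further phase from wetting an interface, a junction or the wall, we assume:

**(NW)** There are affinely independent $z_1,\dots,z_P\in\mathbb R^{P-1}$ and $g\in\mathbb R^{P-1}$ with $|g|<1$ such that $c_{ij}=|z_i-z_j|$ and $\gamma_i-\gamma_j=g\cdot(z_i-z_j)$.

For $P=2$ this says exactly that the contact angle lies in $(0,\pi)$. For $P=3$ and $\sigma=0$ it is the strict triangle inequality.

*Rigorous Sharp Interface Limit Results.* For the Allen–Cahn equation, strong convergence with contact energy was proved in [1] for angles near $90^\circ$ and by Hensel and Moser [16] without that restriction. Triple junctions were treated by Fischer and Marveggio [12] for a special class of potentials.

For the scalar Cahn–Hilliard equation, Alikakos, Bates and Chen [3] proved convergence to smooth flows that stay away from $\partial\Omega$, for initial data built from a high-order expansion. Chen [9] obtained a global varifold limit, and Le [20] identified the limit assuming that it is smooth.

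The work closest to the present one is the weak–strong uniqueness theorem of Fischer, Hensel, Laux and Simon [11]. It concerns two phases, $N\le3$, strong solutions without boundary contact, and the integer rectifiable weak solutions of Hensel and Stinson [17]. Whether Cahn–Hilliard limits belong to that class is posed as a question in [17]. Strong two-phase solutions with contact angle $90^\circ$ were constructed by Abels, Rauchecker and Wilke [2]. We know of no published theorem identifying the limit of (CH) with a strong solution that has a triple junction or a contact line.

*The Method of Proof.* We first show that limits of (CH) obey the Gibbs–Thomson law (MS2) up to an error that is linear in the energy defect. We then compare such a limit $(u,w)$ with the strong solution $(u^*,w^*)$ by a relative energy. Calibrated relative energies for networks come from [10], and the treatment of the defect as an error term from [14].

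The main obstacle is that $\nabla(w-w^*)$ is of order one between the two interfaces. The relative energy inequality therefore contains terms of first order in the distance of the interfaces, while the relative energy is of second order. In [11] this is resolved with Allard's regularity theorem, which we cannot apply to the limits considered here. Instead we cancel the large part of $\nabla(w-w^*)$ by a function $\varphi$ that is the exact gradient of an explicit cubic functional of $u$. The cost of inserting $\varphi$ is then a total time derivative.

*The Main Theorems.* Regular partitions and strong solutions are defined in Section 3.1. Roughly, a regular partition has smooth interfaces, triple junctions and contact lines, and the wells of its phases affinely span $\mathbb R^m$. A strong solution moves such a partition by diffeomorphisms, and $\nabla w^*$ may be unbounded at the junctions and contact lines. The sharp interface energy $E$ is defined in (2.1).

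**Theorem 1.1 (Convergence of (CH) to (MS)).** *Let $N\ge2$ and assume (1.1) and (NW). Let $(u^*,w^*)$ be a strong solution of (MS) on $[0,T]$. Let $(u_\varepsilon,w_\varepsilon)$ solve (CH) with*
$$u_{0,\varepsilon}\to u^*(0)\text{ in }L^2(\Omega),\qquad E_\varepsilon(u_{0,\varepsilon})\to E(u^*(0)).\tag{1.3}$$
*Then, as $\varepsilon\to0$,*

1. *$u_\varepsilon\to u^*$ in $C([0,T];L^2(\Omega))$;*
2. *$w_\varepsilon\rightharpoonup w^*$ in $L^2(0,T;H^1(\Omega))$ and $\nabla w_\varepsilon\to\nabla w^*$ in $L^2(\Omega\times(0,T))$;*
3. *$E_\varepsilon(u_\varepsilon(t))\to E(u^*(t))$ for every $t\in[0,T]$.*

**Theorem 1.2 (Strong Solutions in 2D).** *Let $N=2$. Let $u^0$ be a regular partition that satisfies (MS3), and (MS2) for some $w_0\in H^1(\Omega;\mathbb R^m)$. Then there are $T>0$ and $(u^*,w^*)$ such that $u^*(t)\to u^0$ in $L^2$ and $E(u^*(t))\to E(u^0)$ as $t\downarrow0$, and $(u^*,w^*)$ is a strong solution on $[\tau,T]$ for every $\tau\in(0,T)$.*

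**Remark 1.3.**

1. *Initial data.* No profile is prescribed in (1.3). Such data exist: insert almost optimal one-dimensional profiles of width $O(\varepsilon)$ along the interfaces and the wall. Then interpolate within distance $O(\varepsilon)$ of the junctions and contact lines, at energy cost $O(\varepsilon)$.
2. *Well-posedness of (CH).* Suppose that $f$ is semiconvex and $D\sigma$ is Lipschitz with compact support. Then $E_\varepsilon$ is semiconvex in $H^{-1}$, and solutions are provided by the theory of subdifferential flows [7].
3. *Compatibility.* For affinely independent wells, $w_0$ in Theorem 1.2 exists as soon as $c_{ij}H_{ij}+c_{jk}H_{jk}+c_{ki}H_{ki}=0$ at the triple junctions. Theorem 1.1 applies to all data that are well prepared for some $u^*(\tau)$, $\tau>0$. A diagonal sequence with $\tau\to0$ gives data, well prepared for $u^0$ itself, with $u_\varepsilon\to u^*$ on $[0,T/2]$.
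4. *Limitations.* We obtain no rate of convergence. For $N\ge3$ the existence of the strong solution is a hypothesis, and junctions of codimension three, such as quadruple points, are excluded.
5. *Layout of the proof.* Section 3 constructs a calibration and Section 4 the cubic functional for a flat interface. Section 5 passes to the limit in (CH). Section 6 proves coercivity of the corrected relative energy. Theorem 1.1 is proved in Section 7 and Theorem 1.2 in Section 8.

## 2 Notation and Function Spaces

We use standard facts on $BV$ functions from [4]. A *partition* is $\chi\in BV(\Omega;\{0,1\})^P$ with $\sum\chi_i=1$, identified with $u=\sum\chi_ia_i$. Let $I_{ij}\subset\Omega$ be the common reduced boundary of the phases $i$ and $j$, with normal $n_{ij}$ pointing into phase $j$. Integrals over hypersurfaces are taken with respect to $\mathcal H^{N-1}$, and $\Pi$ is the tangential projection. We set
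$$E(u)=\sum_{i<j}c_{ij}\mathcal H^{N-1}(I_{ij})+\sum_i\gamma_i\int_{\partial\Omega}\chi_i.\tag{2.1}$$
A field $X\in C^1(\overline\Omega;\mathbb R^N)$ is *admissible* if $X\cdot\nu=0$ on $\partial\Omega$. The derivative of $E$ along its flow is
$$\delta E(u)[X]=\sum_{i<j}c_{ij}\int_{I_{ij}}\Pi:\nabla X+\sum_i\gamma_i\int_{\partial\Omega}\chi_i\,\Pi:\nabla X.$$
We write $\operatorname{div}(\psi\otimes X)=(X\cdot\nabla)\psi+\psi\operatorname{div}X$, and $\|\cdot\|$ for $L^2$-norms. The symbol $\lesssim$ hides a constant that is independent of time and of the partition under consideration. Finally,
$$\omega(e)=e\,(1+\log_+(1/e)),\qquad\omega(0)=0.$$

## 3 Coordinates and Calibration

### 3.1 Requirements for the Evolving Partition

**Definition 3.1.** Disjoint open sets $A_1^0,\dots,A_P^0\subset\Omega$ form a *regular partition* if the wells of the nonempty phases affinely span $\mathbb R^m$, and every point of $\overline\Omega$ is the origin of a smooth chart in which $\Omega$ and the phases look like one of the following:

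- (a) $\mathbb R^N$ or a half space, filled by one phase;
- (b) $\mathbb R^N$, divided into two phases by a hyperplane;
- (c) $\mathbb R^2\times\mathbb R^{N-2}$, with $\mathbb R^2$ divided into three phases by three rays at $120^\circ$;
- (d) $\mathbb R^2_+\times\mathbb R^{N-2}$, with the two quadrants of $\mathbb R^2_+$ belonging to two phases.

The phases occurring in a chart are called *active*.

Charts are not conformal, so this puts no restriction on the true angles. Let $\Sigma_{ij}=\overline{A_i^0}\cap\overline{A_j^0}$, let $\Sigma$ be their union, and let $J$ be the set of points of type (c) or (d). Put
$$d=\min\{1,\operatorname{dist}(\cdot,J)\},\qquad\vartheta_i=\min\{1,\operatorname{dist}(\cdot,A_i^0)\},\qquad W_{ij}=\{\operatorname{dist}(\cdot,\Sigma_{ij})\le c_0d\}.$$
For small $c_0>0$, the local models and compactness give
$$\min\{1,\operatorname{dist}(\cdot,\Sigma_{ij})\}\lesssim\vartheta_i+\vartheta_j,\qquad\text{and on }W_{ij}:\quad d\lesssim\vartheta_k\ (k\ne i,j),\quad d\lesssim\operatorname{dist}(\cdot,\partial\Omega).\tag{3.1}$$

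For $l=0,1$, let $\mathcal C^l$ be the Banach space of $C^l$-functions $\phi$ on $\overline\Omega$ or $\Sigma_{ij}$ such that $\nabla^l\phi$ is locally Lipschitz off $J$ and $d^{1/2}\nabla^{l+1}\phi$ is bounded. Integration along paths that move away from $J$ shows $\mathcal C^l\subset C^{l,1/2}$. Distinguishing whether $|x-x'|$ is small compared with $d(x)$, we get
$$|\phi(x)-\phi(x')|\lesssim\|\phi\|_{\mathcal C^0}\,|x-x'|\,d(x)^{-1/2}.\tag{3.2}$$

**Definition 3.2.** A *strong solution* of (MS) on $[0,T]$ consists of $w^*$ and $u^*(t)=\sum a_i1_{\Phi_t(A_i^0)}$, where $(A_i^0)$ is a regular partition and the $\Phi_t$ are diffeomorphisms of $\overline\Omega$, such that
$$\Phi\in C^2([0,T];C^{1,1}(\overline\Omega)),\quad n_{ij}^*\circ\Phi\in C^1([0,T];\mathcal C^1(\Sigma_{ij})),\quad w^*\circ\Phi\in C^1([0,T];\mathcal C^0(\overline\Omega)).$$
Here $n^*_{ij}$ is the normal of $\Gamma_{ij}=\Phi_t(\Sigma_{ij})$. We require (MS2) and (MS3) pointwise. With $B=\partial_t\Phi\circ\Phi^{-1}$, we require (MS1) in the form
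$$\langle\partial_tu^*,\psi\rangle=\int_\Omega u^*\cdot\operatorname{div}(\psi\otimes B)=-\int_\Omega\nabla w^*:\nabla\psi\quad\text{for all }\psi\in H^1(\Omega;\mathbb R^m).\tag{3.3}$$

Integrating by parts on the interfaces, we obtain for admissible $X$
$$\delta E(u^*)[X]=\int_\Omega u^*\cdot\operatorname{div}(w^*\otimes X),\qquad\text{hence}\quad\frac d{dt}E(u^*)=-\|\nabla w^*\|^2.\tag{3.4}$$
Functions, sets and charts on the reference domain are carried along by $\Phi_t$ without change of notation. Thus $D_t=\partial_t+B\cdot\nabla$ annihilates $d$ and $\vartheta_i$.

### 3.2 Existence of a Calibration

The following fields are a time-dependent version of the paired calibrations of Lawlor and Morgan [19]. For mean curvature flow, such fields were constructed in [10] and [15].

**Theorem 3.3 (Calibration).** *Assume (NW) and fix a strong solution. Every $t_0\in[0,T]$ has a neighbourhood $\mathcal I$ in $[0,T]$ on which there are vector fields $\xi_i$ with $\xi_i\circ\Phi\in C^1(\mathcal I;\mathcal C^1(\overline\Omega))$ such that $\xi_{ij}=(\xi_i-\xi_j)/c_{ij}$ satisfies, for some $c>0$,*
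$$\xi_{ij}=n_{ij}^*\text{ on }\Gamma_{ij},\qquad\xi_i\cdot\nu=\gamma_i\text{ on }\partial\Omega,\tag{3.5}$$
$$|\xi_{ij}|\le1-c(\vartheta_i+\vartheta_j)^2,\qquad\big|D_t|\xi_{ij}|^2\big|\lesssim(\vartheta_i+\vartheta_j)^2.\tag{3.6}$$

*Proof.* Fix a reference point $x_0\in\overline\Omega$.

*Step 1: Constant fields.* In this step all normals are evaluated at $(\Phi_{t_0}(x_0),t_0)$. Regard the $z_i$ as points of $\mathbb R^{P-1}\times\{0\}$, and put $\hat g=(g,\sqrt{1-|g|^2})$. Let $S$ be spanned by the $z_i-z_j$ with $i,j$ active, together with $\hat g$ if $x_0\in\partial\Omega$.

By (MS3), the assignments $z_i-z_j\mapsto c_{ij}n_{ij}^*$ and $\hat g\mapsto\nu$ define a linear isometry $S\to\mathbb R^N$. Apply it to the orthogonal projections of the $z_k$ onto $S$, and add a common multiple of $\nu$ if $x_0\in\partial\Omega$. This gives vectors $\bar\xi_k$ such that

- $\bar\xi_i-\bar\xi_j=c_{ij}n_{ij}^*$ for active $i,j$;
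- $|\bar\xi_k-\bar\xi_l|<c_{kl}$ for all other pairs, since then $z_k-z_l\notin S$;
- $\bar\xi_k\cdot\nu=\gamma_k$ for all $k$, if $x_0\in\partial\Omega$.

*Step 2: A rotating frame.* Denote the interfaces and the wall through $x_0$ by $S_\ell$. For $x\in S_\ell$ let $n_\ell(x,t)$ be the corresponding normal at $\Phi_t(x)$, and put $n_\ell^0=n_\ell(x_0,t_0)$. We claim that near $(x_0,t_0)$ there is $R(x,t)\in SO(N)$, of class $C^1$ in time with values in $\mathcal C^1$, such that
$$Rn_\ell^0=n_\ell\quad\text{on }S_\ell.$$

If $x_0\notin J$, there is at most one sheet and the claim is clear. Let $x_0\in J$. In the chart there are three half sheets $S_\ell=\mathbb R_+e_\ell\times\mathbb R^{N-2}$. At a triple junction $e_1+e_2+e_3=0$, and we order the normals cyclically, so that $\sum c_\ell n_\ell=0$ on $J$. At a contact line, $S_2$ and $S_3$ form the wall and $e_2+e_3=0$.

By (MS3) the products $n_\ell\cdot n_{\ell'}$ are constant on $J$. Hence on $J$ there is a rotation $R_J$, depending smoothly on $(n_1,n_2)$, with $R_Jn_\ell^0=n_\ell$.

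Next we seek skew matrices $L_\ell$ on $J$ that obey the same linear relation as the $e_\ell$ and satisfy $L_\ell n_\ell=\partial_{e_\ell}n_\ell$. At a contact line, $L_\ell=\partial_{e_\ell}n_\ell\otimes n_\ell-n_\ell\otimes\partial_{e_\ell}n_\ell$ will do.

At a triple junction, let $\tau_\ell$ be the image of $n_\ell$ under a quarter turn of the normal plane of $\Phi_t(J)$. Vectors $v_\ell\perp n_\ell$ satisfy $\sum v_\ell\cdot L_\ell n_\ell=0$ for all skew triples with sum zero if and only if $v_\ell\wedge n_\ell$ is independent of $\ell$. This means $v_\ell=\lambda\tau_\ell$ for one number $\lambda$. So the linear system has constant rank, and its only solvability condition is
$$\sum_\ell\tau_\ell\cdot\partial_{e_\ell}n_\ell=0.\tag{3.7}$$
The physical image of $e_\ell$ has the form $\lambda_\ell\tau_\ell+e_\ell'$ with $e_\ell'$ tangent to the junction. From $\sum e_\ell=0$ and $\sum c_\ell\tau_\ell=0$ we get $\sum e_\ell'=0$ and $\lambda_\ell=\lambda' c_\ell$. For $e'$ tangent to the junction, $\tau_\ell\cdot\partial_{e'}n_\ell=\tau_\ell\cdot(\partial_{e'}R_J)R_J^\top n_\ell$ is independent of $\ell$, because the matrix is skew. The left side of (3.7) therefore equals
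$$\lambda'\sum c_\ell\,\tau_\ell\cdot\partial_{\tau_\ell}n_\ell=\lambda'\sum c_\ell\big(H_\ell-\operatorname{div}_{\Phi_t(J)}n_\ell\big).$$
This vanishes by (MS2) and (MS3). We take the solution $(L_\ell)$ of least norm, which is $C^{0,1/2}$ on $J$.

Whitney's linear extension operator [24, Ch. VI] extends a $C^{1,1/2}$-jet on $J$ to a function whose second derivatives are $O(d^{-1/2})$. Apply it to the jet with value $R_J$ and derivatives $L_\ell R_J$ in the directions $e_\ell$, and project onto $SO(N)$. The result $R^0$ is of class $\mathcal C^1$, and $n_\ell-R^0n_\ell^0$ vanishes on $J$ together with its gradient along $S_\ell$.

On $S_\ell$ let $\exp\Lambda_\ell$ be the shortest rotation taking $R^0n_\ell^0$ to $n_\ell$. Then $\nabla^l\Lambda_\ell=O(d^{3/2-l})$ for $l\le2$. Extend $\Lambda_\ell$ constantly in the direction normal to $S_\ell$. Choose cut-offs $\theta_\ell$ that are homogeneous of degree zero in the $\mathbb R^2$-variable, equal to one on $S_\ell$, and supported in narrow disjoint sectors. Then $R=\exp(\sum\theta_\ell\Lambda_\ell)R^0$ proves the claim. All operations were bounded linear maps or compositions with smooth functions, so the time regularity is preserved.

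*Step 3: Shortening and gluing.* For each active $i$ choose $\bar e_i$ with $\bar e_i\cdot(\bar\xi_i-\bar\xi_j)>0$ for all other active $j$. If $x_0\in\partial\Omega$, choose it orthogonal to $\nu$, which is possible by transversality. Put $\bar e_k=0$ for inactive $k$. Let $\kappa_i\in C^{1,1}$ be comparable to $\vartheta_i^2$, for instance the square of a regularized distance.

In a small neighbourhood of $x_0$, the fields $R(\bar\xi_i-\kappa_i\bar e_i)$ satisfy (3.5) and the first part of (3.6). The lengths of their differences are independent of time.

Glue finitely many such fields $\xi^\alpha$ with a partition of unity $(\theta_\alpha)$ on the reference domain. Convex combinations preserve (3.5) and the first part of (3.6). Moreover,
$$|\xi_{ij}|^2=\sum_\alpha\theta_\alpha|\xi_{ij}^\alpha|^2-\frac12\sum_{\alpha,\beta}\theta_\alpha\theta_\beta|\xi_{ij}^\alpha-\xi_{ij}^\beta|^2.$$
The differences $\xi^\alpha_{ij}-\xi^\beta_{ij}$ and their material derivatives are Lipschitz and vanish on $\Gamma_{ij}$. With (3.1) this gives the second part of (3.6). ∎

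## 4 The Model Problem on a Cube

Write $x=(y,r)\in\mathbb R^{N-1}\times\mathbb R$ and $Q_R=(-R,R)^N$. Let $U\in BV(Q_3)$ take values in a fixed finite set containing $0$ and $1$. Put $U^0=1_{\{r<0\}}$ and $\bar U=U-U^0$.

Let $S$ be the jump set of $U$, and let $S'\subset S$ be the part with one-sided limits $1$ and $0$. Its normal $n$ points to the side with value $0$. Define
$$\mathsf T=\int_{S'}|n-e_N|^2+\mathcal H^{N-1}(S\setminus S'),\qquad\mathsf V=\int_{Q_3}|\bar U|\,|r|\,dx.$$

Fix an even $k\in C_c^\infty(-1,1)$ that is nonincreasing on $[0,1)$ and has integral one. For $0<s\le1$ put $k_s(x)=s^{-N}\prod_lk(x_l/s)$ and $U_s=k_s*U$. Let
$$p(r)=\int_r^\infty k,\qquad K=k*(p(1-p)),\qquad c_*=-2\int_0^\infty\frac{K'(r)}r\,dr.$$
The function $K$ is smooth, even, compactly supported, nonincreasing on $[0,\infty)$ and not zero. Hence $c_*\in(0,\infty)$.

Let $\Theta$ be a cubic with $\Theta'(a)=a(1-a)/c_*$, and put $\beta(a,a')=\Theta(a)-\Theta(a')-\Theta'(a')(a-a')$. For a Lipschitz weight $b$ supported in $\overline{Q_1}$, define
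$$G(b,U)=\int_0^1\!\!\int b\,\beta(U_s,U_s^0)\,dx\,ds,\qquad\varphi(b,U)=\int_0^1\varphi_s\,ds,\quad\varphi_s=k_s*\big[b\,(\Theta'(U_s)-\Theta'(U_s^0))\big].$$

**Theorem 4.1 (Corrector).** *For $\|b\|_{C^{0,1}}\le1$ the following hold.*

1. *$\varphi\in H_0^1(Q_3)$ and $\|\varphi\|^2+\|\nabla\varphi-b\,\bar Ue_N\|^2\lesssim\mathsf T+\mathsf V$.*
2. *$|G|\lesssim\mathsf T+\mathsf V$.*
3. *$\mathsf V\lesssim\mathsf T+|\{U\notin\{0,1\}\}|+(\int k_1\bar U)^2$.*
4. *Let $U$ and $b$ depend on time, with $U\in L^\infty_tBV\cap H^1_tH^{-1}$ and $b\in C^1_tC^{0,1}$. Then $G$ is absolutely continuous and $\frac d{dt}G(b,U)=\langle\partial_tU,\varphi(b,U)\rangle+G(\partial_tb,U)$.*

*Proof. Vertical lines.* Let $j(y)$ be the number of jumps of $U(y,\cdot)$, and $j'(y)$ the number of those that do not go from $1$ to $0$ as $r$ increases. Then $j\le1+2j'$, and slicing gives $\int j'\lesssim\mathsf T$.

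Call $y$ *good* if $U(y,\cdot)=1_{\{r<h(y)\}}$ for some $h(y)\in[-3,3]$. For bad $y$ put $h(y)=0$. On a bad line either $j'\ge1$, or $U$ is a constant outside $\{0,1\}$. Hence
$$\int_{\rm bad}(1+j)\,dy\lesssim\mathsf T+\mathsf V,\qquad\int h^2\,dy\le2\mathsf V.\tag{4.1}$$
Since $(\int|\bar U|\,dr)^2\lesssim\int|\bar U||r|\,dr$, Young's convolution inequality gives
$$\|U_s-U_s^0\|_{L^2(Q_2)}^2\lesssim\mathsf V/s.\tag{4.2}$$

*Horizontal oscillation.* Project $|D_yU|$ and the measure defining $\mathsf T$ to the $y$-variable, obtaining measures $\lambda$ and $\mathsf e$. By the count above, the part of $S$ over a Borel set $O$ has area $\lesssim|O|+\mathsf e(O)$. The Cauchy–Schwarz inequality gives $\lambda(O)^2\lesssim\mathsf e(O)(|O|+\mathsf e(O))$. Therefore
$$\lambda\le\lambda_1\,dy+C\mathsf e\quad\text{with}\quad\|\lambda_1\|^2\lesssim\mathsf T.\tag{4.3}$$

For $x=(y,r)\in Q_1$ let $U^y(y',r')=U(y,r')$ and $\delta_s(x)=s^{-N}\int_{x+Q_{2s}}|U-U^y|$. Let $D_s(y)$ be the same expression with $r'$ integrated over all of $(-3,3)$. Then
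$$\delta_s\lesssim\min\{1,D_s\},\qquad\int\delta_s\,dr\lesssim sD_s.$$
The Riesz potential estimate for $U(\cdot,r')$ gives, for a.e. $y$,
$$D_s(y)\lesssim\frac1s\int_{|y-y'|_\infty<2s}|y-y'|^{2-N}\,d\lambda(y').$$
The kernel is bounded in $L^1$ uniformly in $s$. By (4.3), $D_s\le D'+D''$ with $\|D'\|^2+\|D''\|_{L^1}\lesssim\mathsf T$. Consequently
$$\|\delta_s\|_{L^2(Q_1)}^2\lesssim s\int\min\{D_s,D_s^2\}\,dy\lesssim s\,\mathsf T.\tag{4.4}$$

*Ad 1.* By (4.2), $\|\varphi_s\|^2\lesssim\mathsf V/s$. Put $A_s(U)=\nabla k_s*\Theta'(U_s)$. Since $b$ is Lipschitz, (4.2) also gives
$$\|\nabla\varphi_s-b\,(A_s(U)-A_s(U^0))\|^2\lesssim\mathsf V/s.$$
At $x\in Q_1$ we have $|A_s(U)-A_s(U^y)|\lesssim\delta_s/s$. For good $y$,
$$A_s(U^y)=\frac1{c_*s}K'\Big(\frac{r-h(y)}s\Big)e_N.$$
For bad $y$, the function $A_s(U^y)$ is $O(1/s)$ and vanishes outside the $2s$-neighbourhood of the jumps of $U(y,\cdot)$. Using (4.1) and (4.4), we find
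$$\Big\|\nabla\varphi_s-\frac b{c_*s}\Big[K'\Big(\frac{r-h}s\Big)-K'\Big(\frac rs\Big)\Big]e_N\Big\|^2\lesssim\frac{\mathsf T+\mathsf V}s.\tag{4.5}$$
In particular $\|\varphi_s\|_{H^1}^2\lesssim(1+\mathsf T)/s$, so the integral defining $\varphi$ converges absolutely in $H_0^1(Q_3)$. Moreover,
$$\int_0^1\frac1{c_*s}K'\Big(\frac rs\Big)ds=-\frac12\operatorname{sign}r-\frac1{c_*}\int_0^r\frac{K'(r')}{r'}\,dr',$$
and the last term is Lipschitz in $r$. So the explicit term in (4.5) integrates to $b\,(1_{\{r<h\}}-U^0+O(|h|))\,e_N$. Minkowski's inequality and (4.1) prove 1.

*Ad 2.* Let $\hat U_s=p((r-h(y))/s)$. Then
$$\int|\hat U_s-U_s^0|^2\,dr\lesssim\min\{|h|,h^2/s\},$$
and the integrand is supported in $|r|\le s+|h|$. On good lines $|U_s-\hat U_s|\lesssim\delta_s$. Since $|\partial_a\beta(a,a')|\lesssim|a-a'|$, replacing $U_s$ by $\hat U_s$ changes the inner integral in $G$ by $O(s\mathsf T+\sqrt{\mathsf T\mathsf V})$ on good lines and by $O(\mathsf T+\mathsf V)$ on bad lines. Replacing next $b(y,r)$ by $b(y,0)$ costs at most
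$$C\int(s+|h|)\min\{|h|,h^2/s\}\,dy\lesssim\mathsf V.$$

It remains to consider $\int_{\mathbb R}\beta(\hat U_s,U_s^0)\,dr=s\,\beta_0(h/s)$. The function $\beta_0$ is smooth, and $|\beta_0(z)|\lesssim\min\{|z|,z^2\}$. It is odd, because $\beta(1-a,1-a')=-\beta(a,a')$ and $p(-r)=1-p(r)$. Hence $|\beta_0(z)|\lesssim\min\{|z|,|z|^3\}$, and $\int_0^1s|\beta_0(h/s)|\,ds\lesssim h^2$. With (4.1) this proves 2.

*Ad 3.* The bounded function $\tilde h(y)=\int\bar U(y,r)k(r)\,dr$ satisfies $|D\tilde h|\lesssim\lambda$. The Riesz potential estimate and (4.3) give, as in (4.4), $\|\tilde h-\int k_1\bar U\|^2\lesssim\mathsf T$. On good lines $\int|\bar U||r|\,dr=h^2/2\lesssim\tilde h^2$. The bad lines have measure $\lesssim\mathsf T+|\{U\notin\{0,1\}\}|$.

*Ad 4.* For fixed $s$ this is the ordinary chain rule. It can be integrated in $s$ because $\|\varphi_s\|_{H^1}\lesssim s^{-1/2}$. ∎

## 5 The Weak Limit of (CH)

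**Definition 5.1.** A *weak solution* of (MS) on $[0,T]$ consists of partitions $u\in C([0,T];L^2)\cap L^\infty(0,T;BV)$, a function $w\in L^2(0,T;H^1)$ and a measurable *defect* $\mathfrak m(t)\ge0$. We require $\langle\partial_tu,\psi\rangle=-\int\nabla w:\nabla\psi$ for all $\psi\in H^1(\Omega;\mathbb R^m)$. We also require that, for some constant $C$, a.e. $t$ and all admissible $X$,
$$\Big|\delta E(u)[X]-\int_\Omega u\cdot\operatorname{div}(w\otimes X)\Big|\le C\,\mathfrak m(t)\,\|\nabla X\|_\infty,\tag{5.1}$$
$$E(u(t))+\mathfrak m(t)+\int_0^t\|\nabla w\|^2\le E(u(0)).\tag{5.2}$$

**Theorem 5.2.** *Assume (1.1). Let $(u_\varepsilon,w_\varepsilon)$ solve (CH), with data satisfying (1.3) for some partition $u_0$ in place of $u^*(0)$. Along a subsequence, $u_\varepsilon\to u$ in $C([0,T];L^2)$, where each $u(t)$ is a partition.*

*Suppose that for every $t\le T'$ the wells taken by $u(t)$ on sets of positive measure affinely span $\mathbb R^m$. Then along a further subsequence $w_\varepsilon\rightharpoonup w$ in $L^2(0,T';H^1)$, and $(u,w)$ is a weak solution on $[0,T']$ for a suitable defect.*

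*Proof. Step 1: Compactness.* By (1.2) and the boundedness of $\sigma$, the bulk energy is bounded and $\nabla w_\varepsilon$ is bounded in $L^2$. Let $\phi_i=\min\{\operatorname{dist}_f(\cdot,a_i),\max_jc_{ij}\}$. For unit vectors $e$,
$$|\partial_e\phi_i(u_\varepsilon)|\le\tfrac\varepsilon2|\partial_eu_\varepsilon|^2+\tfrac1\varepsilon f(u_\varepsilon).\tag{5.3}$$
So $\phi_i(u_\varepsilon(t))$ is bounded in $BV$. The distance of $u_\varepsilon(t)$ to the wells tends to zero in $L^2$, uniformly in $t$. Thus every sequence $u_\varepsilon(t_\varepsilon)$ has a subsequence converging in $L^2$ to a partition. Since $u_\varepsilon$ is bounded in $C^{1/2}([0,T];(H^1)^*)$, the Arzelà–Ascoli theorem gives the first assertion.

*Step 2: The stress tensor.* As in [9], let
$$\mathsf S_\varepsilon=\big(\tfrac\varepsilon2|\nabla u_\varepsilon|^2+\tfrac1\varepsilon f(u_\varepsilon)\big)\mathrm{Id}-\varepsilon\nabla u_\varepsilon^\top\nabla u_\varepsilon.$$
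Then $\operatorname{div}\mathsf S_\varepsilon=\nabla u_\varepsilon^\top w_\varepsilon$. With (CH2) we obtain for admissible $X$
$$\int_\Omega\mathsf S_\varepsilon:\nabla X+\int_{\partial\Omega}\sigma(u_\varepsilon)\,\Pi:\nabla X=\int_\Omega u_\varepsilon\cdot\operatorname{div}(w_\varepsilon\otimes X).\tag{5.4}$$
For $t\le T'$, the vectors $\int u(t)\operatorname{div}X$ with $X\in C_c^\infty(\Omega)$ span $\mathbb R^m$. Otherwise a nonzero linear function of $u(t)$ would be constant. Finitely many $X$ suffice for all $t\le T'$, and (5.4) then bounds the mean of $w_\varepsilon$ by $C(1+\|\nabla w_\varepsilon\|)$.

Hence we may assume $w_\varepsilon\rightharpoonup w$ and, in the weak-$*$ sense,
$$\varepsilon\nabla u_\varepsilon^\top\nabla u_\varepsilon\rightharpoonup\mathsf Q_t\,dt,\qquad\tfrac1\varepsilon f(u_\varepsilon)\rightharpoonup\mathsf F_t\,dt,\qquad\sigma(u_\varepsilon)|_{\partial\Omega}\rightharpoonup\bar\sigma.$$
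Here $\mathsf Q_t\ge0$ and $\mathsf F_t\ge0$ are measures on $\overline\Omega$, and $\bar\sigma\in L^\infty$. Fix a generic $t$ and put $\mu=\frac12\operatorname{tr}\mathsf Q+\mathsf F$ and $\mathsf S=\mu\,\mathrm{Id}-\mathsf Q$. Identity (5.4) holds for $(\mathsf S,\bar\sigma,u,w)$.

*Step 3: Lower bounds by normal derivatives.* Let $M=\partial\Omega\cup\bigcup I_{ij}$, with unit normal $n$. We remove an $\mathcal H^{N-1}$-null set from the $I_{ij}$ so that $\mu\ll\mathcal H^{N-1}$ on them. Let $\mu_0$ be the signed measure on $M$ whose integral is (2.1). We claim
$$\tfrac12\,n\cdot\mathsf Qn+\mathsf F+\bar\sigma\,\mathcal H^{N-1}\llcorner\partial\Omega\ \ge\ \mu_0\quad\text{on }M.\tag{5.5}$$
On $I_{ij}$ this follows by passing to the limit in (5.3) for a countable dense set of directions $e$. On $\partial\Omega$ we argue as in [22]. For small $s$,
$$\sigma(u_\varepsilon(x))+\int_0^s\big(\tfrac\varepsilon2|\partial_\nu u_\varepsilon|^2+\tfrac1\varepsilon f(u_\varepsilon)\big)(x-s'\nu)\,ds'\ge\gamma(u_\varepsilon(x-s\nu)).$$
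Integrate against a nonnegative continuous function of $(x,t)$, and average over $s\in(0,s_0)$. Let $\varepsilon\to0$ and then $s_0\to0$. Since $\gamma$ is bounded and continuous, the $BV$ trace theorem gives (5.5).

Define $\varpi=\mu+\bar\sigma\mathcal H^{N-1}\llcorner\partial\Omega-\mu_0$. By (5.5),
$$\varpi\ge\tfrac12\operatorname{tr}(\Pi\mathsf Q\Pi)\text{ on }M,\qquad\varpi=\mu\text{ off }M.\tag{5.6}$$
With $\mathfrak m=\varpi(\overline\Omega)$, inequality (5.2) follows from (1.2).

*Step 4: $\mathsf Sn=0$ on $M$.* On $\partial\Omega$, test the limit of (5.4) with $s\,\zeta(\operatorname{dist}(\cdot,\partial\Omega)/s)X$. Here $X\in C^1$ is arbitrary, and $\zeta\in C_c^\infty([0,1))$ satisfies $\zeta(0)=0$ and $\zeta'(0)=1$. As $s\to0$ the gradients converge boundedly to $-1_{\partial\Omega}X\otimes\nu$, and the other terms tend to zero.

At $\mathcal H^{N-1}$-a.e. $x_0\in I_{ij}$, the $(N-1)$-dimensional blow-ups of $\mathsf S$ converge to $\mathsf S_0\,\mathcal H^{N-1}\llcorner n^\perp$, where $\mathsf S_0$ is the density of $\mathsf S$ at $x_0$. At a.e. such point we also have $s^{1-N}\int_{B_s(x_0)}(|w|+|\nabla w|)\to0$. Testing with $s^{2-N}X((x-x_0)/s)$ yields $\int_{n^\perp}\mathsf S_0:\nabla X=0$ for all $X\in C_c^1(\mathbb R^N)$. Hence $\mathsf S_0n=0$.

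*Step 5: Conclusion.* By Step 4 and symmetry, $\mathsf S=\mu\Pi-\Pi\mathsf Q\Pi$ on $M$. So the measure $\mathsf S+\Pi\bar\sigma\mathcal H^{N-1}\llcorner\partial\Omega-\Pi\mu_0$ equals $\varpi\Pi-\Pi\mathsf Q\Pi$ on $M$ and $\mathsf S$ off $M$. By (5.6) its total variation is at most $C\mathfrak m$. This is (5.1). ∎

Step 3 applies equally to a time-independent sequence, and gives
$$\liminf_{\varepsilon\to0}E_\varepsilon(u_\varepsilon(t))\ge E(u(t))\quad\text{for every }t.\tag{5.7}$$

## 6 Coercivity Estimate

### 6.1 Assumptions and Error Functional

Fix a strong solution and a calibration on $\mathcal I$. Let $t\in\mathcal I$, let $u$ be any partition, and let $\mathfrak m\ge0$. Put $\eta=u-u^*$, $\vartheta_\chi=\sum\chi_i\vartheta_i$, and
$$\mathcal T=\sum_{i<j}c_{ij}\int_{I_{ij}}(1-\xi_{ij}\cdot n_{ij}),\qquad\mathcal V=\int_\Omega\vartheta_\chi,\qquad\mathcal E=\mathfrak m+\mathcal T+\mathcal V.$$
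We abbreviate $\omega=\omega(\mathcal E)$. Since $2(1-\xi\cdot n)=|n-\xi|^2+1-|\xi|^2$, (3.6) gives
$$\sum_{i<j}\int_{I_{ij}}|n_{ij}-\xi_{ij}|^2+\vartheta_i^2+\vartheta_j^2\lesssim\mathcal T.\tag{6.1}$$

Consider a chart, transported by $\Phi_t$, in which $i$ and $j$ are active. Let $\bar n_{ij}$ be the constant normal of the flattened $\Gamma_{ij}$, and $\bar n$ the normal of the image of $I_{ij}$. The chart is $C^{1,1}$, so comparison with the nearest point of $\Gamma_{ij}$ and (3.1) give
$$|\bar n-\bar n_{ij}|\lesssim|n_{ij}-\xi_{ij}|+\vartheta_i+\vartheta_j.\tag{6.2}$$

We also have
$$\|\eta\|_{L^1}\lesssim\sqrt{\mathcal E},\qquad\int_\Omega|\eta||\psi|\lesssim\sqrt\omega\,\|\psi\|_{H^1}.\tag{6.3}$$
Indeed, let $d_\Sigma=\operatorname{dist}(\cdot,\Sigma)$. Where $\eta\ne0$ we have $d_\Sigma\lesssim\vartheta_\chi$, and the trace theorem gives $\int_{\{d_\Sigma<s\}}|\psi|^2\lesssim s\|\psi\|^2_{H^1}$. The first estimate follows by splitting at $d_\Sigma=\sqrt{\mathcal E}$. The second follows from the Cauchy–Schwarz inequality with the weight $d_\Sigma+\mathcal E$.

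### 6.2 Estimates close to the Junctions and Contact Lines

**Lemma 6.1.** *For $s>0$ and $k\ne i,j$,*
$$\int_{\{d<s\}}\vartheta_\chi\lesssim s\,\mathcal E,\qquad\int_{W_{ij}}d\;\mathrm d|D\chi_k|\lesssim\mathcal E.\tag{6.4}$$
*Consequently*
$$\int_\Omega\vartheta_\chi d^{-1/2}\lesssim\sqrt s\,\mathcal E+s^{-1/2}\mathcal V,\qquad\int_\Omega\min\{1,\vartheta_\chi/d\}\lesssim\omega.\tag{6.5}$$

*Proof.* Work in a transported chart of type (c) or (d), with a cut-off $\zeta\ge0$. If $k$ is inactive, then $\vartheta_k$ is bounded below, and (6.1) gives $\|\zeta\chi_k\|_{BV}\lesssim\mathcal E$. Hence $\int_{\{d<s\}}\zeta\chi_k\lesssim s\mathcal E$.

Let $k$ be active. For the other active phases $l$ put $r_l=x\cdot\bar n_{kl}$. The sector of phase $k$ is convex, so $\vartheta_k$ is comparable to $\sum_l(r_l)_+$.

Fix $l$, and let $\tau$ be the direction of the ray between $k$ and $l$. Then $\tau\cdot\bar n_{kl}=0$. In case (c) we have $\tau\cdot\bar n_{kl'}<0$ for the third phase $l'$. In case (d), $\tau$ points into the domain. For a nondecreasing Lipschitz function $\phi:\mathbb R\to[0,1]$, apply the divergence theorem on $\{\chi_k=1\}$ to
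$$X=(r_l)_+\,\phi(x\cdot\tau)\,\zeta\,\tau.$$
The terms are estimated as follows.

- The volume integral is $\int\chi_k(r_l)_+\phi'\zeta+O(\mathcal V)$.
- The flux through the wall is nonpositive.
- On $I_{kl}$ we have $X\cdot\bar n\le C\vartheta_k|\bar n-\bar n_{kl}|$.
- On $I_{kl'}$ we have $X\cdot\bar n\le-c(r_l)_+\phi\zeta+C\vartheta_k|\bar n-\bar n_{kl'}|$.
- Interfaces with inactive phases have area $O(\mathcal E)$.

By (6.1) and (6.2),
$$\int\chi_k(r_l)_+\phi'\zeta+\int_{I_{kl'}}(r_l)_+\phi\,\zeta\lesssim\mathcal E,$$
where the second term is absent in case (d). Taking $\phi'=(2s)^{-1}1_{(-s,s)}$ and summing over $l$, $k$ and finitely many charts proves the first part of (6.4).

Now take $\phi=1$ in case (c), and exchange the roles of $l$ and $l'$. On $W_{ll'}$ both $r_l$ and $r_{l'}$ are comparable to $d$. This proves the second part of (6.4) near triple junctions of the phases $i,j,k$. On the rest of $W_{ij}$ the weight $\vartheta_k$ is bounded below, and (6.1) applies.

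Finally, (6.5) follows by dyadic summation, using $|\{d<\mathcal E\}|\lesssim\mathcal E$ for the second estimate. ∎

### 6.3 The Relative Energy

Define
$$\mathcal F=\mathfrak m+E(u)-E(u^*)-\int_\Omega\eta\cdot w^*.$$

**Lemma 6.2.** *We have $\mathcal F\ge\frac34\mathcal E-C\mathcal V$ and*
$$\Big|\delta E(u)[B]-\delta E(u^*)[B]-\int_\Omega\eta\cdot\big(\partial_tw^*+\operatorname{div}(w^*\otimes B)\big)\Big|\lesssim\mathcal E.\tag{6.6}$$

*Proof.* By (3.5) and the divergence theorem, $E(u)=\mathcal T+\sum_i\int\chi_i\operatorname{div}\xi_i$. For $u^*$ the tilt term vanishes. Hence
$$\mathcal F=\mathfrak m+\mathcal T+\sum_{i\ne j}\int_\Omega\chi_i\chi_j^*\,g_{ij},\qquad g_{ij}=c_{ij}\operatorname{div}\xi_{ij}-(a_i-a_j)\cdot w^*.\tag{6.7}$$
On $\Gamma_{ij}$ the length $|\xi_{ij}|$ is maximal, so $\operatorname{div}\xi_{ij}=H_{ij}$ there. By (MS2), $g_{ij}=0$ on $\Gamma_{ij}$ at all times, and therefore also $D_tg_{ij}=0$ on $\Gamma_{ij}$. Both functions are bounded in $\mathcal C^0$. By (3.1) and (3.2),
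$$\chi_i\chi_j^*\,(|g_{ij}|+|D_tg_{ij}|)\lesssim\vartheta_\chi d^{-1/2}.\tag{6.8}$$
The first assertion follows from (6.5) with $s$ small.

For the second, transport $u$ to time $\tau$ by $\Phi_\tau\circ\Phi_t^{-1}$, keep $\mathfrak m$ fixed, and differentiate (6.7) at $\tau=t$. The derivative of the left side is the expression in (6.6). The derivative of the last sum is $O(\mathcal E)$ by (6.8) and (6.5).

In $\mathcal T$, the area element has a bounded logarithmic derivative. Unit normals evolve by $\dot n=Z(x,n):=(n\cdot\nabla B\,n)n-\nabla B^\top n$. The integrand therefore has derivative
$$(n_{ij}-\xi_{ij})\cdot\big(Z(x,n_{ij})-D_t\xi_{ij}\big)-\tfrac12D_t|\xi_{ij}|^2.$$
The function $Z(x,\xi_{ij})-D_t\xi_{ij}$ is Lipschitz and vanishes on $\Gamma_{ij}$. By (3.1) and (3.6), the derivative is $O(|n_{ij}-\xi_{ij}|^2+\vartheta_i^2+\vartheta_j^2)$. Now use (6.1). ∎

### 6.4 The Corrector

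Let $\rho_0>0$ be small, and put $\rho=\min\{\rho_0,c_1d\}$ with a small fixed $c_1$. Take a Whitney covering of $\Sigma\setminus J$ at scale $\rho$, by cubes in the charts of a fixed finite atlas. This gives cubes $Q_\alpha$ of side $6\rho_\alpha$, with $\rho_\alpha\le\rho_0$ comparable to $\rho$ on $Q_\alpha$, and cut-offs $\theta_\alpha\ge0$, such that:

- each $Q_\alpha$ lies in one $W_{ij}$ and is centred on $\Sigma_{ij}$;
- in its coordinates $(y,r)$, phase $i$ is $\{r<0\}$ and phase $j$ is $\{r>0\}$;
- the cubes have bounded overlap;
- $\theta_\alpha$ is supported in the concentric cube of side $2\rho_\alpha$, and $|\nabla\theta_\alpha|\lesssim1/\rho_\alpha$;
- $\sum\theta_\alpha\le1$, with equality where $d_\Sigma<c_2\rho$.

The constants here are independent of $\rho_0$.

We transport these objects by $\Phi_t$. Let $r_\alpha$ be the last coordinate as a function on $\Omega$, and let $\jmath_\alpha$ be the Jacobian, so that $dx=\jmath_\alpha\,dy\,dr$. Put
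$$[a]_\alpha=a_i-a_j,\qquad U_\alpha=\frac{(u-a_j)\cdot[a]_\alpha}{|[a]_\alpha|^2},\qquad b_\alpha=\theta_\alpha\,\jmath_\alpha\,\frac{B\cdot\nabla r_\alpha}{|\nabla r_\alpha|^2}.$$
In the coordinates $(y,r)$, both $b_\alpha$ and $\partial_tb_\alpha$ are bounded and have Lipschitz constant $O(1/\rho_\alpha)$.

Let $\mathsf T_\alpha,\mathsf V_\alpha$ be the quantities of Section 4 for $U_\alpha$ on $Q_\alpha$. By (6.1), (6.2), (6.4) and (6.5),
$$\sum\rho_\alpha\mathsf T_\alpha\le C\mathcal E,\qquad\sum\mathsf V_\alpha\le C\mathcal V,\qquad\sum\mathsf V_\alpha/\rho_\alpha\le C(\rho_0)\,\omega,\tag{6.9}$$
with $C$ independent of $\rho_0$.

Rescale $Q_\alpha$ to $Q_3$, and multiply $G$ by $\rho_\alpha^{N+1}$ and $\varphi$ by $\rho_\alpha$. This defines $G_\alpha(b)$ and $\varphi_\alpha(b)$, for which the chain rule of Theorem 4.1 still holds. For $b\in\{b_\alpha,\partial_tb_\alpha,\theta_\alpha\}$ that theorem gives
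$$|G_\alpha(b)|\lesssim\rho_\alpha^2\mathsf T_\alpha+\mathsf V_\alpha,\qquad\|\varphi_\alpha(b)\|^2+\|\nabla\varphi_\alpha(b)-b\,\bar U_\alpha\nabla r_\alpha\|^2\lesssim\epsilon_\alpha:=\rho_\alpha\mathsf T_\alpha+\frac{\mathsf V_\alpha}{\rho_\alpha}.\tag{6.10}$$
Define
$$\mathcal G=\sum|[a]_\alpha|^2G_\alpha(b_\alpha),\qquad\mathcal G'=\sum|[a]_\alpha|^2G_\alpha(\partial_tb_\alpha),\qquad\varphi=\sum[a]_\alpha\,\frac{\varphi_\alpha(b_\alpha)}{\jmath_\alpha}.$$

**Lemma 6.3.** *We have $|\mathcal G|+|\mathcal G'|\le C(\rho_0\mathcal E+\mathcal V)$ with $C$ independent of $\rho_0$. The series for $\varphi$ converges in $H^1(\Omega;\mathbb R^m)$. With constants depending on $\rho_0$,*
$$\|\varphi\|+\|\nabla\varphi\|_{L^1}\lesssim\sqrt\omega,\qquad\Big|\int_\Omega\eta\cdot\operatorname{div}(\psi\otimes B)-\int_\Omega\nabla\varphi:\nabla\psi\Big|\lesssim\sqrt\omega\,\|\psi\|_{H^1}.\tag{6.11}$$

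*Proof.* Everything except the last estimate follows from (6.9), (6.10), (6.3) and bounded overlap.

The term $\int\eta\cdot\psi\operatorname{div}B$ is covered by (6.3). The bounded function $\eta-\sum\theta_\alpha[a]_\alpha\bar U_\alpha$ vanishes unless $\vartheta_\chi\gtrsim\rho$. By (6.5), its $L^2$-norm is $O(\sqrt\omega)$. It remains to treat $\int\theta_\alpha\bar U_\alpha\,B\cdot\nabla\psi_\alpha$, where $\psi_\alpha=[a]_\alpha\cdot\psi$. Write
$$B=\frac{B\cdot\nabla r_\alpha}{|\nabla r_\alpha|^2}\nabla r_\alpha+M_\alpha\nabla r_\alpha,\qquad M_\alpha=\frac{B\otimes\nabla r_\alpha-\nabla r_\alpha\otimes B}{|\nabla r_\alpha|^2}.$$
By (6.10), up to an error $O(\sqrt{\epsilon_\alpha}\,\|\nabla\psi\|_{L^2(Q_\alpha)})$ the integral equals
$$\int\nabla\big(\varphi_\alpha(b_\alpha)/\jmath_\alpha\big)\cdot\nabla\psi_\alpha+\int M_\alpha\nabla\varphi_\alpha(\theta_\alpha)\cdot\nabla\psi_\alpha.$$
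The matrix $M_\alpha$ is skew and Lipschitz. Integration by parts turns the second integral into $-\int\varphi_\alpha(\theta_\alpha)\operatorname{div}M_\alpha\cdot\nabla\psi_\alpha$, which has the size of the error. Summation over $\alpha$ and (6.9) finish the proof. ∎

### 6.5 Coercivity of the Corrected Relative Energy

Let $\mathcal N=\|\eta\circ\Phi_t\|^2_{(H^1)^*}$.

**Theorem 6.4 (Coercivity).** *There are $\rho_0,\delta,\Lambda>0$ such that $\|\eta\|_{L^1}\le\delta$ implies*
$$\mathcal F+\mathcal G+\Lambda\mathcal N\ge\tfrac14\mathcal E.$$

*Proof.* By Lemmas 6.2 and 6.3 we can fix $\rho_0$ such that $\mathcal F+\mathcal G\ge\frac12\mathcal E-C\mathcal V$. It suffices to show that for every small $s>0$ there are $\delta>0$ and $C_s$ with
$$\mathcal V\le Cs\,\mathcal E+C_s\mathcal N\quad\text{if }\|\eta\|_{L^1}\le\delta.\tag{6.12}$$

The set $\{d<s\}$ contributes at most $Cs\mathcal E$ by (6.4). Take a covering as in Section 6.4 with $s$ in place of $\rho_0$, and keep the finitely many cubes that meet $\{d\ge s\}$. There is $s'>0$ such that $\vartheta_\chi\ge s'$ in the following two situations:

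- a phase other than $i,j$ occurs in one of these cubes;
- $\eta\ne0$ at a point of $\{d\ge s\}$ outside these cubes.

By Theorem 4.1, 3., each of these cubes satisfies
$$\int_{Q_\alpha}\vartheta_\chi\le C\rho_\alpha^2\mathsf T_\alpha+C_s\mathcal N+C_s|\{\vartheta_\chi\ge s'\}|.$$
Summing and using (6.9), we obtain $\mathcal V\le Cs\mathcal E+C_s\mathcal N+C_s|\{\vartheta_\chi\ge s'\}|$.

Let $\zeta\ge0$ be Lipschitz, zero on $[0,s'/2]$ and one on $[s',\infty)$. By (6.1), the function $\sum\chi_k\zeta(\vartheta_k)$ has $BV$-norm at most $C_s\mathcal E$. It vanishes where $\eta=0$. The Sobolev and Hölder inequalities give $|\{\vartheta_\chi\ge s'\}|\le C_s\delta^{1/N}\mathcal E$. For small $\delta$ this proves (6.12). ∎

## 7 Difference Estimate and Proof of the Convergence Theorem

### 7.1 Difference Estimate

**Theorem 7.1 (Weak–Strong Uniqueness).** *Assume (NW). Let $(u^*,w^*)$ be a strong solution and $(u,w,\mathfrak m)$ a weak solution on $[0,T]$, with $u(0)=u^*(0)$. Then $u=u^*$, $w=w^*$ and $\mathfrak m=0$ a.e.*

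*Proof.* Suppose that $u=u^*$ on $[0,t_0]$. Then $\nabla w=\nabla w^*$ on $[0,t_0]$, and by (3.4) inequality (5.2) holds with initial time $t_0$. It therefore suffices to prove the theorem on some short interval $[0,T_1]$. We choose it so that a calibration exists and $\|\eta\|_{L^1}$ is as small as needed.

Put $v=w-w^*$ and
$$\mathcal D(\psi)=\int_\Omega\nabla v:\nabla\psi+\int_\Omega\eta\cdot\operatorname{div}(\psi\otimes B).$$
Mollification in time shows that, for $\psi\in C_tH^1\cap C_t^1L^2$,
$$\frac d{dt}\int_\Omega\eta\cdot\psi=-\int_\Omega\nabla v:\nabla\psi+\int_\Omega\eta\cdot\partial_t\psi.\tag{7.1}$$

*Step 1: The relative energy.* Combine (5.2), (3.4) and (7.1) with $\psi=w^*$. For a.e. $t$,
$$\mathcal F(t)\le\int_0^t\Big(-\|\nabla v\|^2-\int\nabla w^*:\nabla v-\int\eta\cdot\partial_tw^*\Big).$$
By (3.3), the middle term equals $\int u^*\cdot\operatorname{div}(v\otimes B)$, which is
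$$\int u\cdot\operatorname{div}(w\otimes B)-\int u^*\cdot\operatorname{div}(w^*\otimes B)-\int\eta\cdot\operatorname{div}(w^*\otimes B)-\int\eta\cdot\operatorname{div}(v\otimes B).$$
Using (5.1), (3.4) and (6.6), we arrive at
$$\mathcal F(t)\le\int_0^t\big(-\mathcal D(v)+C\mathcal E\big).\tag{7.2}$$

*Step 2: The corrector.* For $\hat\psi\in H^1$, the transported density $\psi=(\hat\psi/|\det D\Phi_t|)\circ\Phi_t^{-1}$ solves $\partial_t\psi+\operatorname{div}(\psi\otimes B)=0$. So (7.1) gives
$$\langle\partial_t(\eta\circ\Phi_t),\hat\psi\rangle=-\mathcal D(\psi).\tag{7.3}$$
In the coordinates of $Q_\alpha$ the function $u^*$ does not depend on time. Hence, for $\phi\in H_0^1(Q_\alpha)$,
$$|[a]_\alpha|^2\langle\partial_tU_\alpha,\phi\rangle=-\mathcal D\big([a]_\alpha\,\phi/\jmath_\alpha\big).$$
Apply Theorem 4.1, 4., and sum over $\alpha$. Dominated convergence applies, because the partial sums of $\varphi$ are bounded in $H^1$ uniformly in time. Since $\mathcal G(0)=0$,
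$$\mathcal G(t)=\int_0^t\big(-\mathcal D(\varphi)+\mathcal G'\big).\tag{7.4}$$
Let $z=v+\varphi$. By (6.11),
$$\Big|\mathcal D(\psi)-\int\nabla z:\nabla\psi\Big|\lesssim\sqrt\omega\,\|\psi\|_{H^1}.\tag{7.5}$$
Adding (7.2) and (7.4), we obtain
$$\mathcal F(t)+\mathcal G(t)\le\int_0^t\big(-\|\nabla z\|^2+C\sqrt\omega\,\|z\|_{H^1}+C\mathcal E\big).\tag{7.6}$$

*Step 3: The mean value.* The set $\Omega\setminus\Phi_0(J)$ is connected. As in Step 2 of the proof of Theorem 5.2, there are smooth fields $X_1,\dots,X_m$, compactly supported in it, such that the vectors $\int u(t)\operatorname{div}X_l$ form a basis of $\mathbb R^m$, uniformly for small $t$. For small $t$, $\nabla w^*$ is bounded on their supports.

Let $X$ be one of these fields. In $\Pi:\nabla X=(n\cdot n)\operatorname{div}X-n\cdot\nabla X\,n$, replace the first factor $n$ of each term by $\xi_{ij}$. By (6.1) and the perimeter bound,
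$$\delta E(u)[X]=\sum_i\int\chi_i\operatorname{div}\big(\xi_i\operatorname{div}X-\nabla X^\top\xi_i\big)+O(\sqrt{\mathcal E}).$$
For $u^*$ the same formula holds without error. Subtract (3.4) from (5.1), and use (6.3) and the boundedness of $\mathcal E$. This gives $|\int u\cdot\operatorname{div}(v\otimes X)|\lesssim\sqrt{\mathcal E}$. By Poincaré's inequality,
$$\Big|\int_\Omega v\Big|\lesssim\|\nabla v\|_{L^1}+\sqrt{\mathcal E}.\tag{7.7}$$
With (6.11) we conclude that $\|z\|_{H^1}\lesssim\|\nabla z\|+\sqrt\omega$.

*Step 4: Conclusion.* By (6.3), $\mathcal N\lesssim\omega$. By (7.3) and (7.5),
$$\frac d{dt}\mathcal N\lesssim\sqrt\omega\,(\|\nabla z\|+\sqrt\omega).$$
Add $\Lambda$ times this inequality to (7.6). Theorem 6.4 and Young's inequality yield the difference estimate
$$\frac14\mathcal E(t)+\frac12\int_0^t\|\nabla z\|^2\le C\int_0^t\omega(\mathcal E)\quad\text{for a.e. }t\le T_1.$$
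The function $\omega$ is nondecreasing and $\int_0^1de/\omega(e)=\infty$. Osgood's lemma gives $\mathcal E=0$ a.e. Hence $u=u^*$ and $\mathfrak m=0$. Then $\nabla v=0$, and (7.7) gives $v=0$. ∎

### 7.2 Proof of Theorem 1.1

From any sequence $\varepsilon\to0$ extract a subsequence with $u_\varepsilon\to u$ as in Theorem 5.2. Let $T_*\in[0,T]$ be maximal with $u=u^*$ on $[0,T_*]$.

The volumes of the phases of $u$ are continuous in time. So the spanning condition of Theorem 5.2 holds up to $T'=\min\{T,T_*+\tau\}$ for some $\tau>0$. Theorems 5.2 and 7.1 give $(u,w)=(u^*,w^*)$ on $[0,T']$. Therefore $T'=T_*=T$.

The limit does not depend on the subsequence. This proves assertion 1 and the weak convergence of $w_\varepsilon$.

By (1.2), (1.3) and (3.4), for every $t$,
$$\limsup_{\varepsilon\to0}\Big(E_\varepsilon(u_\varepsilon(t))+\int_0^t\|\nabla w_\varepsilon\|^2\Big)\le E(u^*(t))+\int_0^t\|\nabla w^*\|^2.$$
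Each summand is lower semicontinuous, the first by (5.7). Hence each converges, which gives assertions 2 and 3. ∎

## 8 Existence of Strong Solutions in 2D

### 8.1 Transformation to the Initial Network

Let $N=2$ and take $u^0$ as the reference partition. Then $J$ is finite, and $\Sigma$ consists of smooth arcs and closed curves $\Sigma_\ell$. We parametrize them by arclength $s$, with tangent $\tau_\ell$ and normal $n_\ell=\tau_\ell^\perp=n_{ij}$. Write $c_\ell=c_{ij}$, $[a]_\ell=a_i-a_j$, and
$$\langle\varrho,\psi\rangle=\sum_\ell\int_{\Sigma_\ell}\varrho_\ell\,[a]_\ell\cdot\psi.$$
Since $\Omega\setminus J$ is connected, the $[a]_\ell$ span $\mathbb R^m$.

Let $q=(q_p)_{p\in J}$, with $q_p\in\mathbb R^2$ at triple junctions and $q_p\in\mathbb R$ at contact points. Choose a smooth family of diffeomorphisms $\Psi_q$ of $\overline\Omega$ with $\Psi_0=\mathrm{id}$. Near a triple junction let it be the translation by $q_p$. Near a contact point let it shift the arclength variable of the boundary normal coordinates by $q_p$. In both cases $D\Psi_q(p)$ is a rotation.

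For functions $h_\ell$ vanishing at the end points, consider the curves $X_\ell=\Psi_q\circ(\mathrm{id}+h_\ell n_\ell)$. They satisfy (MS3) provided that
$$\text{the three }h_\ell'\text{ agree at each triple junction, and }h_\ell'=0\text{ at contact points}.\tag{8.1}$$

Under (8.1), the field $h_\ell n_\ell$ agrees to first order with $h'(p)(x-p)^\perp$ at each $p\in J$. Extend it to $\Omega$ as the sum of these linear fields, smoothly cut off, and of the remainders. Each remainder is extended constantly in the normal direction and multiplied by a cut-off supported in $W_{ij}$, with $l$-th derivatives $O(d^{-l})$. This defines a linear operator $\mathsf E$, bounded from $C^{1,\theta}$ to $C^{1,\theta}(\overline\Omega)$ for $0<\theta\le1$, with $\mathsf Eh=0$ on $\partial\Omega$. Put $\Phi=\Psi_q\circ(\mathrm{id}+\mathsf Eh)$.

As unknown we use the linearized normal displacement $\varrho_\ell=h_\ell+n_\ell\cdot\partial_q\Psi|_{q=0}\,q$. The map $(q,h)\mapsto\varrho$, with $h_\ell\in H^1_0$, is an isomorphism onto
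$$\mathbb V=\Big\{\varrho\in\prod H^1(\Sigma_\ell):\ \sum\pm c_\ell\varrho_\ell(p)=0\text{ at each triple junction }p\Big\}.$$
The sign is $+$ for arcs that start at $p$. For $r\ge2$ let $\mathbb D^r$ be the subspace of $\mathbb V\cap H^r$ given by (8.1).

The three nonlinear quantities are as follows.

- The Dirichlet form pulls back to the form with matrix $\mathsf M(\varrho)=\det D\Phi\,D\Phi^{-1}D\Phi^{-\top}$.
- Normal velocity times length element is $\partial_tX_\ell\cdot(\partial_sX_\ell)^\perp=:(\mathsf N(\varrho)\partial_t\varrho)_\ell$. By (MS3), $\mathsf N(\varrho)$ maps $\mathbb V$ into $\mathbb V$. Both $\mathsf M\in L^\infty$ and $\mathsf N\in\mathcal L(\mathbb V)$ depend smoothly on small $\varrho\in\mathbb D^2$, and are the identity at $\varrho=0$.
- The curvature is affine in $h_\ell''$. Hence $H_\ell(\varrho)=-\partial_s\mathsf A_\ell+\mathsf B_\ell$ with smooth functions $\mathsf A_\ell,\mathsf B_\ell$ of $(s,q,h_\ell,h_\ell')$, where $\mathsf A_\ell=0$ if $h_\ell'=0$.

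At the end points $\mathsf A_\ell=h_\ell'(1+h_\ell'^2)^{-1/2}$. So for $\varrho\in\mathbb D^2$ the boundary terms cancel, and
$$\sum c_\ell\int H_\ell\kappa_\ell=\sum c_\ell\int(\mathsf A_\ell\kappa_\ell'+\mathsf B_\ell\kappa_\ell)\quad\text{for all }\kappa\in\mathbb V.\tag{8.2}$$
The derivative of $c_\ell H_\ell$ at $\varrho=0$ is $(\mathsf L\varrho)_\ell=c_\ell(-h_\ell''+\mathsf B_\ell^1\varrho)$, where $\mathsf B^1_\ell\varrho$ is linear in $(q,h_\ell,h_\ell')$.

Let $\zeta\in C_c^\infty([0,2))$ equal one on $[0,1]$, and put $\zeta_T(t)=\zeta(t/T)$. We write $w^*\circ\Phi=\zeta_Tw_0+w$ and solve on $0<t<1$
$$\int\nabla w:\nabla\psi+\langle\partial_t\varrho,\psi\rangle=\int F_1:\nabla\psi+\langle F_2,\psi\rangle\ \ \text{for all }\psi\in H^1,\qquad\mathsf L\varrho-[a]\cdot w=F_3,\qquad\varrho(0)=0,\tag{8.3}$$
where
$$F_1=\nabla w-\nabla(w+\zeta_Tw_0)\,\mathsf M(\varrho),\quad F_2=(\mathrm{Id}-\mathsf N(\varrho))\partial_t\varrho,\quad F_3=\mathsf L\varrho-c\,(H(\varrho)-H(0)).\tag{8.4}$$
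For $t\le T$ this is (MS).

### 8.2 The Linear Problem

Let $H_t^r$ denote Sobolev–Slobodeckij spaces on $(0,1)$, with zero initial value when $r>\frac12$. Put
$$\mathbb E=\big(H_t^{9/10}\mathbb V\cap H_t^{2/5}\mathbb D^{5/2}\big)\times H_t^{2/5}H^1(\Omega),$$
$$\mathbb F=H_t^{2/5}L^2(\Omega)\times H_t^{-1/10}\mathbb V\times\big(H_t^{9/10}\mathbb V^*\cap H_t^{2/5}H^{1/2}(\Sigma)\big),$$
where $H^{1/2}(\Sigma)=\prod H^{1/2}(\Sigma_\ell)$.

**Lemma 8.1.** *Problem (8.3) has a bounded linear solution operator $\mathbb F\to\mathbb E$, $(F_1,F_2,F_3)\mapsto(\varrho,w)$.*

*Proof.* Replace $\partial_t$ by $\lambda\in\mathbb C$ with $\operatorname{Re}\lambda$ large. Read the second equation weakly in $\mathbb V^*$, using the form
$$\sum c_\ell\int\big(h_\ell'\kappa_\ell'+(\mathsf B_\ell^1\varrho)\kappa_\ell\big)=\sum c_\ell\int\varrho_\ell'\kappa_\ell'+O\big(\|\varrho\|_\infty\|\kappa\|_{\mathbb V}+\|\varrho\|_{\mathbb V}\|\kappa\|_\infty\big).$$
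We claim that
$$\|w\|_{H^1}+|\lambda|^{1/2}\|\varrho\|_{\mathbb V}\lesssim\|F_1\|+|\lambda|^{-1/2}\|F_2\|_{\mathbb V}+|\lambda|^{1/2}\|F_3\|_{\mathbb V^*}.\tag{8.5}$$

Subtracting $F_2/\lambda$ from $\varrho$, we may assume $F_2=0$. Test the first equation with $\bar w$. Add $\lambda$ times the conjugate of the second equation tested with $\bar\varrho$. The coupling terms cancel. Since $\operatorname{Re}\lambda\ge0$,
$$\|\nabla w\|^2+|\lambda|\|\varrho\|_{\mathbb V}^2\lesssim\|F_1\|^2+|\lambda|\|F_3\|_{\mathbb V^*}^2+|\lambda|\|\varrho\|_\infty^2.$$
The expression $\|\varrho\|_-=\|\langle\varrho,\cdot\rangle\|_{(H^1)^*}$ is a norm on $C^0$. The first equation gives $|\lambda|\|\varrho\|_-\le\|\nabla w\|+\|F_1\|$. By Ehrling's lemma, $\|\varrho\|_\infty\le\epsilon\|\varrho\|_{\mathbb V}+C_\epsilon\|\varrho\|_-$. So the last term is absorbed for large $|\lambda|$. The mean of $w$ is controlled by the second equation, because the $[a]_\ell$ span $\mathbb R^m$. This proves (8.5).

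The system is a compact perturbation of a coercive one on $\mathbb V\times H^1$. It is therefore uniquely solvable, with holomorphic dependence on $\lambda$. If $F_3\in H^{1/2}(\Sigma)$, the second equation gives
$$\|\varrho\|_{H^{5/2}}\lesssim\|\varrho\|_{\mathbb V}+\|w\|_{H^1}+\|F_3\|_{H^{1/2}},$$
and its natural boundary conditions are (8.1).

Extend the data to $\mathbb R$ with support in $[0,2]$, and apply the Laplace transform. The theorems of Plancherel and Paley–Wiener give the assertion. ∎

### 8.3 Proof of Theorem 1.2

*Existence.* By interpolation, the first factor of $\mathbb E$ embeds into $H_t^{17/30}\mathbb D^2$. Since $17/30>1/2$, this space consists of continuous functions and is stable under smooth compositions. Functions of this time regularity multiply $H_t^r$ for $|r|<1/2$. This controls $F_1$ and $F_2$.

It also controls $F_3$ in $H_t^{2/5}H^{1/2}$, because $F_3$ is affine in $h''$ with coefficients in $H_t^{17/30}H^1$. For the $H_t^{9/10}\mathbb V^*$-norm of $F_3$ we use (8.2), and the fact that $(q,h,h')$ lies in the Banach algebra $H_t^{9/10}L^2\cap L^\infty$.

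Thus (8.4) is a smooth map of $(\varrho,w,\zeta_T)\in\mathbb E\times H_t^{2/5}$ into $\mathbb F$ near the origin. At the origin it vanishes together with its derivative in $(\varrho,w)$. Moreover $\|\zeta_T\|_{H_t^{2/5}}\lesssim T^{1/10}$.

For small $T$, Lemma 8.1 and the implicit function theorem yield a locally unique small solution. Since $\varrho(t)\to0$ in $\mathbb D^2$, the partition and its energy converge as $t\downarrow0$.

*Smoothness in time.* We use Angenent's parameter trick [5]. For $\lambda\le1$ close to $1$, the pair $(\varrho,w)(\lambda\,\cdot)$ solves the same problem with $\mathsf N$ replaced by $\lambda^{-1}\mathsf N$ and $\zeta_T$ by $\zeta_T(\lambda\,\cdot)$. These data depend smoothly on $\lambda$. By local uniqueness, so does $(\varrho,w)(\lambda\,\cdot)\in\mathbb E$.

Hence $(t\partial_t)^j(\varrho,w)\in\mathbb E$ for all $j$, and $(\varrho,w)\in C^\infty((0,1);\mathbb D^{5/2}\times H^1)$.

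*Regularity in space.* On $[\tau,T]$ the function $\hat w=w+w_0$ solves
$$\int\nabla\hat w\,\mathsf M:\nabla\psi=-\langle\mathsf N\partial_t\varrho,\psi\rangle.$$
The matrix and the density are smooth in time with values in $C^{0,1/2}$. The $W^{1,4}$-estimate for the Neumann problem, applied inductively, bounds every $\partial_t^j\hat w$ in $C^{0,1/2}(\overline\Omega)$.

For small $c$, the ball of radius $c\,d(x)$ around $x$ meets at most one arc, or else the wall. On it we use the local $C^{1,\theta}$-estimate, with small $\theta>0$, for divergence-form equations. Near the wall this is the conormal Schauder estimate. Near an arc it is the estimate up to each side of the arc, for piecewise Hölder coefficients and right sides in divergence form [18, 21]. It applies because, after flattening, a density $V$ on $\{r=0\}$ equals $\partial_r(V1_{\{r>0\}})$.

Scaling and induction on $j$ give, on each side of the arc,
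$$|\nabla\partial_t^j\hat w|+d^\theta[\nabla\partial_t^j\hat w]_\theta\le C_j\,d^{-1/2}.$$
So $\hat w$ is smooth in time with values in $\mathcal C^0$. Solving (MS2) for $h''$ shows that the same holds for $h''$. Therefore $\Phi$ is smooth in time with values in $C^{1,1}$, and $n^*\circ\Phi$ with values in $\mathcal C^1$. This verifies Definition 3.2 on $[\tau,T]$. ∎
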